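# Independent Sets of Dynamic Weighted Rectangles: A Constant Approximation in Subpolynomial Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Selecting overlap-free map labels of different sizes and priorities amounts to finding a maximum weight independent set of axis-parallel rectangles. We study this problem when rectangles are inserted and deleted over time. The known dynamic algorithms either lose a logarithmic factor, or take $n^{\delta}$ time per update with a ratio that grows as $\delta$ tends to zero.

We give a fully dynamic $200$-approximation for rectangles of arbitrary height, width and weight, with worst-case update time $2^{O(\log^{2/3}n\,\log\log n)}=n^{o(1)}$. The algorithm is randomized and works against an adaptive adversary. It maintains the value of its solution and reports the solution on request, within the same time bound per rectangle. We also obtain a deterministic static $200$-approximation in time $n\cdot2^{(\log\log n)^{O(1)}}$. To our knowledge, this is the first constant approximation for weighted rectangles in almost-linear time.

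## 1 Introduction

A map usually offers more labels than it can display. If labels are modeled by their bounding boxes, a legible selection is an *independent set* of axis-parallel rectangles, that is, a set of pairwise disjoint rectangles [2]. Labels differ in size and in importance, so the natural objective is the total weight of the selected rectangles. We call this problem Max-WIS.

On interactive maps the candidate labels change, and the selection should be updated without solving the problem again. Bhore, Li and Nöllenburg [5] gave fully dynamic constant approximations for unweighted rectangles of a common height. We remove both restrictions.

Weights cause a particular difficulty. A good solution can spread its weight evenly over logarithmically many scales, with the rectangles of each scale fitting tightly between those of the others. A constant approximation must then combine a constant fraction of all scales. Moreover, a few updates can move the two sides of a narrow corridor, and thereby change which of a very large number of rectangles fit into it.

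**Related Work.** For static instances, Agarwal et al. [2] gave an $O(\log n)$-approximation, and Adamaszek et al. [1] gave a quasi-polynomial approximation scheme. Mitchell [16] obtained the first constant ratio for unweighted rectangles. Chalermsook and Walczak [8] obtained ratio $O(\log\log n)$ with weights. Two very recent preprints give polynomial-time algorithms with ratios $2+\varepsilon$ [10] and $1+\varepsilon$ [14] for weighted rectangles. Fan and Kang [9] gave a $1280$-approximation in $O(n\log n)$ time for unweighted rectangles and asked whether this time can be matched with weights.

In the dynamic setting, Henzinger et al. [13] maintain an $O(\log^{d-1}N)$-approximation for weighted boxes in $[0,N]^d$ in polylogarithmic time. They also show that, under the Exponential Time Hypothesis, a dynamic approximation scheme in the plane needs polynomial update time. Constant ratios with polylogarithmic update time are known for squares [13] and unweighted disks [6]. Bhore and Chan [4] achieve amortized update time $n^{O(\delta)}$ for arbitrary rectangles. Their ratio is $O(1/\delta^2)$ without weights, and $O(\log\log n)$ with weights for fixed $\delta$. They use a static algorithm as a black box, but the loss in $\delta$ comes from their reduction and remains for any choice of that algorithm.

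**Results and Organization.** Our main result, Theorem 12, is a dynamic $200$-approximation for Max-WIS with worst-case update time $2^{O(\log^{2/3}n\log\log n)}$. Corollary 13 answers the question of Fan and Kang up to a factor $2^{(\log\log n)^{O(1)}}$. Corollary 14 gives a dynamic $O(\log^{d-2}n)$-approximation in dimension $d$. The proofs do not use the static results above.

Section 3 shows that a constant fraction of an optimal solution forms a tree of boxes whose sides lie on small local grids. A box with at most one side off its grid can be tabulated, because its value is monotone in that side. A box with two opposite sides off the grid is a corridor as described above. Evaluating it is a large weighted interval scheduling problem, which Section 4 solves approximately while reading little of the input. Section 5 combines these parts.

Several ingredients have precedents.

- Lemma 3 uses that a rectangle cannot be obstructed in both directions, in the spirit of Mitchell's nesting argument [16].
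- Lemma 4 adapts the sampling and separator technique of [1].
- Gajjala et al. [11] classify rectangles by the direction of their first cut, and combine guillotine cuts with subproblems of polylogarithmic size. They also prove that guillotine cuts alone cannot give a constant ratio.
- Rounding to small grids is central to [4].
- Evaluating an iterative method by nested sampling is known from optimal stopping and stochastic packing [7, 12]. Our convergence proof resembles Arimoto's [3].

## 2 Model and Notation

Let $\mathcal R$ be a dynamic set of at most $n$ rectangles with positive weights, initially empty. We write $\mathrm{OPT}$ for the maximum weight of an independent set, and $\mathrm{OPT}(B)$ for this maximum among the rectangles contained in $B$. We use the real RAM with random numbers, exponentials and logarithms. Guarantees hold with probability $1-n^{-c}$, for any fixed $c$, over polynomially many operations. The solution must be kept implicitly, since inserting one very heavy rectangle can force $\Omega(n)$ changes in every constant approximation.

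We keep the side coordinates on each axis sorted, with left and bottom sides first in case of ties. Willard's list labeling [17] assigns them increasing integer labels of size $O(n)$, with $O(\log^2n)$ relabelings per update in the worst case. A relabeling is a deletion followed by an insertion. We may therefore assume that all rectangles are open and have even integer coordinates in $[0,N]$, where $N=2^s=O(n)$. We take $s$ to be at least a sufficiently large constant, and $o(1)$ refers to $s\to\infty$.

**Boxes and cells.** A *box* is a nonempty open rectangle with integer corners in $[0,N]^2$. A *dyadic interval* has the form $(i2^j,(i+1)2^j)$ with integers $i,j\ge0$. A *cell* is a box that is a product of two dyadic intervals. Let $Q(B)$ be the smallest cell containing a box $B$, and let $h(B)\in[0,2s]$ be the binary logarithm of the area of $Q(B)$. Every box $B$ contains the center of $Q(B)$. Thus, if $B$ lies in a cell $Q$ and avoids its center, then $Q(B)\subsetneq Q$.

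We define a measure $\nu$. For each cell that equals $Q(R)$ for some $R\in\mathcal R$, place at its center a mass equal to the largest weight of such an $R$. These centers are integer points. A cell contains exactly the centers of its subcells, so $\nu$ restricted to a cell depends only on the rectangles inside that cell.

**Lemma 1.** *Every box $B$ satisfies $\mathrm{OPT}(B)\le\nu(B)$. Moreover, $\sum_Q\nu(Q)\le(s+1)^4\,\mathrm{OPT}$, where the sum is over all cells.*

*Proof.* The first claim holds because $\nu(R)\ge w(R)$ for every $R\in\mathcal R$. Cells have $(s+1)^2$ shapes, and cells of one shape are disjoint. Hence the total mass is at most $(s+1)^2\,\mathrm{OPT}$, and every point lies in at most $(s+1)^2$ cells. ∎

Let $b=s^{O(1)}$ be a parameter fixed in Lemma 6. The *grid* $G(Q)$ of a cell $Q$ consists of the lines supporting its sides and at most $b$ integer quantile lines in each direction. The quantile lines are chosen so that each open strip of $Q$ between consecutive parallel lines has mass at most $\nu(Q)/b$. There are none if $\nu(Q)=0$.

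**Simple families.** A *$k$-region* is a union of bounded faces of an arrangement of at most $k$ horizontal and $k$ vertical lines. We ignore boundaries, and a region need not be connected. Start with a $k$-region and repeatedly split a part into two $k$-regions. A family of disjoint boxes is *$k$-simple* if some such process has every member as a final part. It is *guillotine* if this can be done with all parts being rectangles.

Subfamilies of $k$-simple families are $k$-simple. Simplicity is also preserved when a nondecreasing map is applied to the coordinates on each axis and empty boxes are dropped. To see this, apply the map to the defining lines of all regions.

**Lemma 2.** *Suppose the boxes with sides on a given set of $M$ lines have nonnegative values. A $k$-simple family of such boxes with maximum total value can be found in time $M^{O(k)}2^{O(k^2)}$.*

*Proof.* Mapping every coordinate to the nearest given one shows that all regions may be assumed to use the given lines. There are $M^{O(k)}2^{k^2}$ such regions. Process them by increasing area. The optimum of a region is the largest of zero, its own value if it is a box, and the sums of optima over its splits into two $k$-regions. ∎

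## 3 A Hierarchy of Boxes in Every Independent Set

This section is purely structural. The algorithm never computes the objects constructed here.

### 3.1 Guillotine Cuts That Cross Few Rectangles

A *cutting tree* is a binary tree of boxes with root $(0,N)^2$, in which every internal node is divided into its two children by an axis-parallel line.

**Lemma 3.** *Every independent set $S$ has a subset $S'$ of weight at least $(\frac12-o(1))w(S)$ and a cutting tree of depth $O(s^2)$ with the following properties. No leaf contains a member of $S'$. Each internal node contains only $O(s^3)$ members of $S'$ that are contained in neither child.*

*Proof.* Let $R\in S$ and $Q(R)=I\times J$. Call $R$ *horizontally blocked* if another member of $S$ meets $Q(R)$ and has an $x$-range containing $I$. Define *vertically blocked* symmetrically. If both held, the two blockers would intersect. They would then be equal and would contain $R$, which is impossible. After exchanging the axes if necessary, we keep at least half of the weight by discarding all horizontally blocked rectangles.

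For a dyadic interval $J$, let $S_J$ be the remaining rectangles with $y$-range inside $J$. We define sets $X_J\subseteq\{0,\dots,N\}$ of *fences* from the top down. Start with the fences of the parent of $J$, or with $\{0,N\}$ at the top. Extend them to a maximal set such that no $x$-range of a member of $S_J$ contains two fences.

Consider consecutive fences $f<f'$ of $X_J$. We claim that at most $4(s+1)$ remaining rectangles $R$ have a cell of the form $I\times J$ and an $x$-range meeting $(f,f')$.

Let $e$ be the rightmost endpoint of an $x$-range in $S_J$ containing $f$, or $e=f$ if there is none. Define $e'$ symmetrically from $f'$. Suppose that $I$ contains none of $f,e,e',f'$. Then the midpoint of $I$ is an integer in $(f,f')$. By maximality, some $x$-range in $S_J$ contains this midpoint and one of $f,f'$, say $f$. It follows that $I\subseteq(f,e)$. The rectangle defining $e$ then blocks $R$ horizontally, a contradiction. The claim follows, since disjoint rectangles have distinct cells and a point lies in at most $s+1$ dyadic intervals.

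When a fence is created, declare it a *cut* with probability $1/s$, independently. Inherited fences keep their status, and $0$ and $N$ are cuts. Discard a rectangle with cell $I\times J$ if its $x$-range contains a cut of $X_J$. This has probability at most $1/s$, so with probability at least $1/2$ we discard at most $2w(S)/s$. The probability that some $X_J$ has $3s^2$ consecutive fences without a cut is at most $4N^2e^{-3s}<1/2$. Fix an outcome that is good in both respects, and let $S'$ be what remains.

Build the tree as follows. Given a box with $y$-range $J$, divide it at all cuts of $X_J$, using a balanced tree of vertical lines. These lines cross no member of $S'$ contained in the box. Unless $|J|=1$, halve each resulting strip horizontally and recurse. A rectangle contained in a strip and crossed by its halving line has a cell of the form $I\times J$. By the claim there are $O(s^3)$ of these. Leaves have height one and contain no rectangle. ∎

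### 3.2 Making a Family Simple

The next lemma discards only members of the first family. This matters because it will be applied at every level of a hierarchy, where the second family carries all the lower levels.

**Lemma 4.** *Let $\mathcal O$ be a set of at most $m$ disjoint weighted boxes. Let $\mathcal C$ be a guillotine family of boxes disjoint from them. Suppose that no line supporting a horizontal side of a box in $\mathcal O$ meets a box in $\mathcal C$. Then, after discarding an $O(1/\log m)$ fraction of the weight of $\mathcal O$, the union of the two families is $O(\log^7m)$-simple.*

*Proof.* Put $z=\lceil\log^6m\rceil$. We recursively split a region, initially $(0,N)^2$, that contains a subset $\mathcal O_1\subseteq\mathcal O$ of weight $W_1$.

Draw $z$ members of $\mathcal O_1$ independently, with probabilities proportional to weight. Only $O(m^4)$ subsets of $\mathcal O_1$ arise as the set of members met by a box. By a union bound there is a sample such that every box avoiding it meets weight $O(W_1\log m/z)$.

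Extend the horizontal sides of the sampled boxes in both directions until they hit another sampled box or the boundary of the square. This divides the square into $O(z)$ rectangular faces, including the sampled boxes. Each member of $\mathcal C$ lies in one face. The adjacency graph of the faces is planar, and each box meets a connected set of faces.

Assign the weight of each member of $\mathcal O_1$ to one face that it meets. The planar separator theorem [15] states that a vertex-weighted planar graph on $v$ vertices has $O(\sqrt v)$ vertices whose removal leaves two mutually nonadjacent sets, each with at most $2/3$ of the weight. Apply it, and discard the unsampled boxes that meet a separator face. They weigh $O(W_1\log m/\sqrt z)$.

Split the current region into its intersections with the two sides and with the individual separator faces. A sampled box in the separator becomes a final part. Recurse on the two sides. Once $W_1\le w(\mathcal O)/m^2$, stop and discard $\mathcal O_1$.

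The recursion has depth $O(\log m)$, so every region uses $O(z\log m)$ lines. The total fraction discarded is $O(\log^2m/\sqrt z)+1/m$. No member of $\mathcal C$ has been cut. Finally, intersect each terminal region that contains members of $\mathcal C$ with the guillotine decomposition of $\mathcal C$. This needs two more lines in each direction. ∎

### 3.3 Box Trees

A *box tree* is a rooted tree of boxes with two kinds of nodes, *containers* and *leaves*. The root is the container $(0,N)^2$. The children of a container form a $k$-simple family of at most $p$ boxes inside it. A leaf has no children and *holds* one input rectangle contained in it. The weight $w(Z)$ of a node is the total weight held in its subtree. The next lemma fixes $k$ and $p$.

**Lemma 5.** *There are $k=O(\log^7s)$ and $p=s^{O(1)}$ such that every independent set of weight $W$ yields a box tree of weight at least $(\frac1{12}-o(1))W$, in which each leaf equals the rectangle it holds and*
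$$\sum_{\text{containers }Z}\ \max\{w(B):B\text{ is a container child of }Z\}=o(W).\tag{1}$$
*An empty maximum counts as zero.*

*Proof.* Apply Lemma 3. Discard the rectangles lighter than $W/N^3$, which weigh at most $W/N$ together. Put $g=s^7$ and $\tau_j=Wg^{\,i-9j}$ for $j\ge0$, where $i\in\{0,\dots,8\}$.

*Weight classes.* A rectangle has *class* $j$ if its weight lies in $(\tau_j/g^4,\tau_j/g]$. Each weight in $(0,W]$ has a class for exactly three of the nine choices of $i$. Fix a choice for which at least a third of the weight has a class, and discard the other rectangles. All nonempty classes have $j<s$.

Give each node of the cutting tree the weight of the rectangles it now contains. Let $\mathcal P_j$ consist of the maximal nodes of weight at most $\tau_j$. These are nested partitions of the square, and $\mathcal P_0$ consists of the square alone. The subtree of a node of weight at most $M$ has $O(s^2M/\tau_j)$ nodes heavier than $\tau_j$. Consequently:

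- $|\mathcal P_j|=O(s^2W/\tau_j)$ for $j\ge1$.
- A box of $\mathcal P_j$ contains $O(s^2g^9)$ boxes of $\mathcal P_{j+1}$.
- Only $O(s^5W/\tau_j)$ rectangles lie in no box of $\mathcal P_j$.

For every $j$, discard the rectangles of class $j$ that lie in no box of $\mathcal P_j$. This costs $O(s^6W/g)=o(W)$. Each box of $\mathcal P_j$ contains at most $g^4$ rectangles of class $j$.

*Choosing a direction.* A rectangle $E$ of class $j$ is an *elder* of $R$ if the class of $R$ exceeds $j$ and both lie in the same box of $\mathcal P_j$. The *guides* of $R$ are the lines supporting the sides of its elders.

Suppose that $R$ meets both a horizontal and a vertical guide. Then it contains their intersection point. Of the two elders involved, let $E$ have the larger class $j$. There are at most $g^4W/\tau_j$ choices for $E$. The other elder has some class $j'\le j$ and lies in the box of $\mathcal P_{j'}$ containing $E$, which leaves at most $sg^4$ choices. So there are $O(sg^8W/\tau_j)$ such points for this $j$. Each lies in at most one rectangle $R$, whose weight is at most $\tau_{j+1}/g=\tau_j/g^{10}$. Summing over $j$, these rectangles weigh $O(s^2W/g^2)=o(W)$.

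After exchanging the axes if necessary, the rectangles that meet none of their horizontal guides therefore weigh at least $(\frac1{12}-o(1))W$. Keep only these.

*The tree.* The root has level $0$. Let $Z$ be a container of level $j<s$, lying in a box of $\mathcal P_j$. Its leaf children are the rectangles of class $j$ inside $Z$. For each $P\in\mathcal P_{j+1}$, cut $Z\cap P$ along all lines supporting horizontal sides of these leaves, and remove the leaves. What remains consists of boxes, and these are the container children of $Z$.

A rectangle of larger class inside $Z$ lies in one of these boxes, because the leaves are its elders. Thus every kept rectangle becomes a leaf. The number of children of $Z$ is $O(s^2g^{17})$, which defines $p$.

The container children form a guillotine family. Indeed, we can follow the cutting tree down to $\mathcal P_{j+1}$, then make the horizontal cuts, and then make vertical cuts. Lemma 4 with $m=g^4$ makes the children $k$-simple, at the cost of an $o(1)$ fraction of the weight of the leaf children. Each rectangle is a leaf child only once, so the total cost is $o(W)$.

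It remains to prove (1). The root contributes at most $\tau_1\le W/g$. Let $j\ge1$ and $P\in\mathcal P_j$. The sides of the level-$j$ containers in $P$ lie on sides of $P$, or on the $O(sg^4)$ lines contributed by earlier classes in the boxes enclosing $P$. Hence there are $O(s^2g^8)$ such containers. Each contributes at most $\tau_{j+1}$. The total for level $j$ is $O(s^4W/g)$, and (1) follows. ∎

### 3.4 Rounding to the Grids

A box tree is *aligned* if the following hold for every container $Z$.

1. Every side of a child lies on a line of $G(Q(Z))$ or on a side of $Z$.
2. No container child contains the center of $Q(Z)$ or shares a corner with $Z$.

The containers of an aligned tree have distinct cells. Two containers with the same cell share its center, so one is a descendant of the other, contrary to the second condition.

**Lemma 6.** *For $b=ps^5$ there is an aligned box tree of weight at least $(\frac1{192}-o(1))\,\mathrm{OPT}$.*

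*Proof.* Apply Lemma 5 to an optimal solution, and process the containers from the top down. Let $Z$ be the current one. The lines of $G(Q(Z))$ divide $Z$ into open columns and rows. For each column, toss a fair coin to select one of its two bounding $x$-coordinates. *Collapsing* the column maps all coordinates strictly inside it to the selected one. Treat rows in the same way.

For a child $B$, call a column or row *active* if the coordinate of a side of $B$ lies strictly inside it. Collapse the at most four active columns and rows in all boxes of the subtree of $B$. This is a nondecreasing map on each axis, so nesting and simplicity are preserved in the subtree. On the children themselves it has the same effect as collapsing all columns and rows, so they remain a $k$-simple family in $Z$.

Delete empty boxes and leaves that no longer contain their rectangle. Also delete, with their subtrees, the at most five container children that violate the second condition. By (1), deletions of this last kind cost $o(\mathrm{OPT})$ in total. The final tree is aligned.

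Call a leaf *thin* at $Z$ if, just before $Z$ is processed, it lies within an active column or row of the child whose subtree contains it. By Lemma 1, the leaves that are thin at $Z$ weigh at most $4p\,\nu(Q(Z))/b$. The processed containers have distinct cells. So, for every outcome of the coins, the leaves that are ever thin weigh at most $4p(s+1)^4\,\mathrm{OPT}/b=o(\mathrm{OPT})$.

Now follow one leaf until it becomes thin or is deleted. Suppose its right side moves while the leaf is in the subtree of the child $B$. The column involved does not have the left side of $B$ strictly inside it, since otherwise the leaf would be thin. So it contains the right side of $B$, and after the move the two right sides coincide. From then on, the right side of the leaf lies on the right side of each container above it that is still to be processed. It never moves again.

The same holds for the other three sides, and sides that move in the same step use different coins. Hence the leaf depends on at most four coins, each of them fair given the past. With probability at least $1/16$ they all move its sides outward. In that case the leaf can be lost only by being thin or through a violation of the second condition. Taking expectations proves the lemma. ∎

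## 4 Interval Scheduling in Subpolynomial Time

Let $J$ be a dyadic interval of length at most $N$, and call its unit subintervals *slots*. A *range* is a nonempty run of consecutive slots. Each dyadic $J'\subseteq J$ has a number $u(J')\ge0$ and *owns* at most $\Delta=s^{O(1)}$ *jobs*. Such a job $A$ is a range inside $J'$ with a reward $r_A\in[0,u(J')]$. Its *depth* is $\log_2(|J|/|J'|)$. We seek disjoint jobs of large total reward.

The instance is given by an oracle. For any $J'$ it returns the jobs of $J'$, their rewards, $u(J')$, and $U(J')=\sum_{J''\subseteq J'}u(J'')$. In this section an oracle call takes unit time.

Let each $J'$ place $\Delta$ atoms of mass $u(J')$: one on the last slot of each of its jobs, and the remaining ones on its own last slot. Call the resulting measure $\sigma$. Then $\sigma(J)=\Delta U(J)$, and the last slot of every job $A$ has mass at least $r_A$. The mass $\sigma(J')$ is $\Delta U(J')$ plus the mass placed in $J'$ by its proper ancestors. For any range $K$ we can therefore compute $\sigma(K)$, and sample a slot of $K$ according to $\sigma$, in time $s^{O(1)}$ by descending the dyadic tree.

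**Lemma 7.** *Let $\varepsilon,\xi\in(0,\frac14)$ be at least $s^{-O(1)}$. Let $V$ be the maximum total reward of disjoint jobs inside a range $K$. In time $2^{O(\varepsilon^{-2}\log^3s)}$ we can compute a number $E$ such that, with high probability,*
$$(1-3\varepsilon)V-6\xi\sigma(K)\le E\le V.$$

*Proof.* Consider only slots of $K$ and jobs inside $K$ with positive reward. A slot lies in at most $D=(s+1)\Delta$ jobs. Put $q=\lceil\varepsilon^{-1}\ln(1/\xi)\rceil$ and
$$\psi(t)=\xi+\min(t,1)^q,\qquad \Psi(t)=\int_0^t\psi .$$
For a nonnegative vector $x$ indexed by jobs, define
$$\ell_x(y)=\sum_{A\ni y}x_A,\qquad \Pi(x)=\sum_y\sigma(y)\Psi(\ell_x(y)),\qquad F(x)=r\cdot x-\Pi(x).$$
The function $F$ is concave. Its partial derivatives are $r_A-P_A(x)$, where $P_A(x)=\sum_{y\in A}\sigma(y)\psi(\ell_x(y))$.

*The maximum of $F$ is close to $V$.* Let $\pi(y)$ be the optimum for the jobs ending at or before slot $y$, and let $\mu(y)=\pi(y)-\pi(y-1)$. Then $\mu(K)=V$, and $\mu(A)\ge r_A$ for all jobs. A positive $\mu(y)$ is at most the reward of some job ending at $y$, so $0\le\mu\le\sigma$. Since $t\le1+\Psi(t)$, we get
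$$r\cdot x\le\sum_y\mu(y)\ell_x(y)\le V+\Pi(x).$$
Thus $F(x)\le V$ for all $x$. Let $x^*$ be $1-\varepsilon$ times the indicator vector of an optimal solution. Then $\Psi(\ell_{x^*}(y))\le2\xi$ for all $y$, so $F(x^*)\ge(1-\varepsilon)V-2\xi\sigma(K)$.

*The iteration.* Start with $x^0_A=\xi/D$. For $T=\lceil(1+q\ln(D/\xi))/\varepsilon\rceil$ rounds, replace $x$ by $x'$, where
$$x'_A=c_Ax_A,\qquad c_A=(r_A/\widehat P_A)^{1/q},$$
and $\widehat P_A$ is any estimate with $P_A(x)\le\widehat P_A\le e^{\varepsilon}P_A(x)$. If $x_A\le1$, the last slot of $A$ shows that $P_A(x)\ge r_Ax_A^q$. Hence all coordinates stay in $(0,1]$.

We have $\psi(vt)\le v^q\psi(t)$ for $v\ge1$, and the reverse inequality for $v\le1$. Integration gives, for all $c>0$,
$$\Psi(ct)-\Psi(t)\le t\,\psi(t)\,\frac{c^{q+1}-1}{q+1}.$$
For a slot $y$ in some job, $\ell_{x'}(y)$ is a convex combination of the numbers $c_A\ell_x(y)$, with coefficients $x_A/\ell_x(y)$. By convexity of $\Psi$, and because $P_A(x)c_A^q\le r_A$,
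$$(q+1)\big(\Pi(x')-\Pi(x)\big)\le\sum_Ax_AP_A(x)(c_A^{q+1}-1)\le r\cdot x'-\sum_Ax_AP_A(x).$$
Rearrange and sum over the rounds. Using $\Pi(x^0)\le2\xi\sigma(K)$, we obtain
$$\sum_{t<T}\sum_Ax^t_A\big(P_A(x^t)-r_A\big)\le F(x^T)+(q+1)\Pi(x^0)\le V+2(q+1)\xi\sigma(K).\tag{2}$$
In every round we also have $r_A-P_A\le r_A\ln(r_A/P_A)\le r_A(q\ln c_A+\varepsilon)$. The logarithms telescope, so
$$\sum_{t<T}\sum_Ax^*_A\big(r_A-P_A(x^t)\big)\le V\big(q\ln(D/\xi)+\varepsilon T\big).\tag{3}$$
By concavity, the left sides of (2) and (3) add up to at least $\sum_{t<T}(F(x^*)-F(x^t))$. Dividing by $T\ge q+1$ gives
$$\max_{t<T}F(x^t)\ge(1-3\varepsilon)V-4\xi\sigma(K).$$

*Local evaluation.* We never write down $x^t$. Since $\psi\in[\xi,2]$, a suitably scaled average over $M=O(s/(\varepsilon\xi)^2)$ independent slots, drawn from $A$ according to $\sigma$, is a valid $\widehat P_A$ with high probability. For the analysis, draw these samples in advance for all jobs and rounds. There are $N^{O(1)}$ such pairs, so all estimates are valid with high probability.

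The algorithm draws a sample when it is first needed and remembers it. One coordinate of $x^{t+1}$ needs at most $1+MD=s^{O(1)}$ coordinates of $x^t$. It can therefore be computed in time $s^{O(T)}$. Finally,
$$F(x)=\sum_y\sigma(y)\Big[\sum_{A\ni y}\frac{r_Ax_A}{\sigma(A)}-\Psi(\ell_x(y))\Big],$$
and the bracket has absolute value at most $2D$ for every iterate. Thus $s^{O(1)}$ further samples estimate every $F(x^t)$ within $\xi\sigma(K)$. Return the largest estimate minus $\xi\sigma(K)$. The time bound follows from $T=O(\varepsilon^{-2}\log^2s)$. ∎

In our application, rewards are themselves estimates, nested up to $2s$ times. We cannot afford $\varepsilon=1/s$ in Lemma 7. Instead, we arrange that a job suffers an error only in proportion to its depth. Fix $\theta=1/(400s)$. For $\alpha\ge0$, let $V_\alpha$ be the optimum when every reward is multiplied by $e^{-\alpha\cdot\mathrm{depth}}$.

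**Lemma 8.** *Let $\eta\in(0,1)$ be at least $s^{-O(1)}$. With high probability we can do each of the following.*

*(a) Compute a number in $[V_\theta-\eta U(J),\,V_0]$ in time $2^{O(s^{2/3}\log s)}$.*

*(b) List disjoint jobs with positive rewards summing to at least $V_\theta-\eta U(J)$. If $m$ jobs are listed, the time is $(m+1)\,2^{O(s^{2/3}\log s)}$.*

*Proof.* Put $\lambda=\lceil s^{2/3}\log s\rceil$, $\varepsilon=\theta\lambda/6$ and $\zeta=\eta/((s+1)\Delta)$. Then $1-3\varepsilon\ge e^{-\theta\lambda}$.

A *task* $(d,K)$ consists of a range $K$ inside a dyadic interval of depth $d$. Let $V(d,K)$ be the optimum for the jobs of depth at least $d$ inside $K$, with rewards multiplied by $e^{-\theta(\mathrm{depth}-d)}$. To *expand* the task, form two kinds of options.

- Each job inside $K$ of depth in $[d,d+\lambda)$ is an option, worth its full reward.
- Mark the endpoints of these jobs, of $K$, and of the dyadic intervals of depth $d+\lambda$ meeting $K$. Each task $(d+\lambda,K')$ with $K'\subseteq K$ and marked endpoints is an option. Estimate $V(d+\lambda,K')$ by Lemma 7 with $\xi=\zeta/6$. If the estimate is $E$, the option is worth $E-(s+1-d-\lambda)\zeta\sigma(K')$.

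There are $2^{O(\lambda)}$ options, and each estimate takes time $2^{O(\lambda)}$. Choose disjoint options of positive worth and maximum total worth, by the usual dynamic program for intervals.

Take a solution attaining $V(d,K)$. Cut $K$ at the endpoints of its jobs of depth less than $d+\lambda$, and at the dyadic endpoints of depth $d+\lambda$. Each deeper job of the solution lies in one resulting range $K'$ not covered by the shallower jobs. The jobs in $K'$ contribute at most $e^{-\theta\lambda}V(d+\lambda,K')\le E+\zeta\sigma(K')$. Hence the chosen options are worth at least
$$V(d,K)-(s+1-d)\zeta\sigma(K).\tag{4}$$
For the task $(0,J)$ this equals $V_\theta-\eta U(J)$. The chosen options are worth at most $V_0$, since Lemma 7 never overestimates. This proves (a).

For (b), output the chosen jobs and recursively expand the chosen tasks. By (4) and induction, a chosen task yields at least its worth in rewards. In particular, it yields at least one job. So there are at most $1+(s+1)m$ expansions. ∎

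## 5 200-Approximation Algorithm with Subpolynomial Update Time

Put $\eta=1/(p^2s^5)$. The *extended grid* $G^+(Q)$ is the union of $G(Q)$ and the grids $G(Q(B))$ for all boxes $B\subseteq Q$ with sides on $G(Q)$. It has $s^{O(1)}$ lines.

Every cell $Q$ with $\nu(Q)>0$ stores a list $\mathcal L(Q)$ of entries $(B,v)$, where $B\subseteq Q$ is a box avoiding the center of $Q$. An entry promises that an independent set of weight at least $v>0$ can be reported inside $B$. The lists of all other cells are empty. For a box $B\subseteq Q$, let $\mathrm{val}_Q(B)$ be the largest of the following: zero, the weights of input rectangles inside $B$, and the values of entries of $\mathcal L(Q)$ whose boxes lie inside $B$.

**Evaluating a box.** Let $Z$ be a box with $Q(Z)=I\times J$. Consider a cell $Q'=I\times J'$ with $J'\subseteq J$ that meets $Z$. We call $Z\cap Q'$ its *frame*. The *frame lines* are the lines supporting the sides of the frame and the lines of $G^+(Q')$ that meet the frame.

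A *horizontal piece* owned by $Q'$ is the part of the frame between two horizontal frame lines. Its reward is the maximum of $\sum_B\mathrm{val}_{Q'}(B)$ over all $k$-simple families inside the piece with sides on frame lines. By Lemma 2, a reward can be computed in time $2^{(\log s)^{O(1)}}$.

The $y$-ranges of the horizontal pieces form an instance of Section 4, with $u(J')=\nu(I\times J')$ and $U(J)\le(s+1)\nu(Q(Z))$. We verify below that rewards are bounded by $u$. Exchanging the axes gives a second instance, of *vertical pieces*. Let $\Phi_\alpha(Z)$ be the larger of the two values $V_\alpha$.

Multiply the rewards in both instances by $e^{-\theta\cdot\mathrm{depth}}$, and apply Lemma 8(a) with error parameter $\eta/(s+1)$. Let $\mathrm{est}(Z)$ be the larger result minus $\eta\nu(Q(Z))$. Then
$$\Phi_{2\theta}(Z)-2\eta\nu(Q(Z))\le\mathrm{est}(Z)\le\Phi_\theta(Z)-\eta\nu(Q(Z)).\tag{5}$$
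We record which direction gave the larger result. In that direction, Lemma 8(b) with the original rewards lists pieces of total reward at least $\mathrm{est}(Z)$.

**Building a list.** Suppose the lists of all proper subcells of $Q$ are available. Prescribe three of the four sides of a box on lines of $G^+(Q)$. The boxes inside $Q$ that have these sides and avoid the center of $Q$ are nested. Group them by their cell into at most $s+1$ *chains*.

For each chain and each positive multiple $v\le\nu(Q)$ of $\eta\nu(Q)$, call a box *accepted* if its estimate is at least $v$. If the largest box of the chain is accepted, use binary search to find an accepted box $B$ that is the smallest in the chain or whose predecessor is rejected. Add $(B,v)$ to $\mathcal L(Q)$, together with its recorded direction. The estimates need not be monotone for this search to be well defined. The whole list takes $s^{O(1)}$ estimates.

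Every entry satisfies $v\le\mathrm{OPT}(B)$. Indeed, by induction on cell area, the reward of a piece of $B$ is at most the optimum inside that piece, and so $v\le\Phi_0(B)\le\mathrm{OPT}(B)$ by (5). Lemma 1 then gives the required bound $\nu(Q')$ on the rewards owned by $Q'$.

**Insertion/Deletion:** We maintain dynamic range trees for the heaviest rectangle inside a box and for the mass of a box. They support updates and queries, and hence quantile searches, in time $s^{O(1)}$.

After a rectangle $R$ is inserted or deleted, update these trees and the mass at the center of $Q(R)$. Then visit the at most $(s+1)^2$ cells containing $R$ in order of increasing area. For each one, recompute its grids, its sums $U$ in both directions, and its list. The data of a cell depend only on the rectangles and cells inside it, so all other cells remain valid. The maintained value is $\max\{0,\mathrm{est}((0,N)^2)\}$.

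**Reporting:** If the maintained value is positive, start with $Z=(0,N)^2$. List pieces of $Z$ by Lemma 8(b) in the recorded direction, and compute an optimal family for each piece. Each box of positive value in such a family owes its value to an input rectangle or to a list entry. Output the rectangle, or recurse on the box of the entry.

By induction, the output is independent and weighs at least the maintained value. Every listed piece leads to at least one output rectangle. The recursion has depth at most $2s+1$, since cells strictly shrink.

It remains to show that the maintained value is large.

**Lemma 9.** *If $Z\subseteq Z'$ and $Q(Z)=Q(Z')$, then $\Phi_{2\theta}(Z)\le\Phi_{2\theta}(Z')$.*

*Proof.* Take disjoint pieces of $Z$, say horizontal ones. For each owner $Q'$, move the sides of $Z\cap Q'$ to those of $Z'\cap Q'$, and fix the frame lines between them. This maps pieces to pieces with the same owner and preserves simplicity. It only enlarges boxes, so rewards do not decrease. The $y$-range of a piece grows only across the top or bottom of $Z$, and each of these sides is touched by at most one piece. Hence the pieces stay disjoint. ∎

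**Lemma 10.** *Let $B\subseteq Q$ avoid the center of $Q$ and have at least three sides on $G^+(Q)$. Then $\mathrm{val}_Q(B)\ge\Phi_{2\theta}(B)-3\eta\nu(Q)$.*

*Proof.* We may assume that the right side is positive. Let $v$ be the largest multiple of $\eta\nu(Q)$ not exceeding $\Phi_{2\theta}(B)-2\eta\nu(Q)$. Then $0<v\le\mathrm{OPT}(B)\le\nu(Q)$. By Lemma 9 and (5), the search for $v$ in a chain containing $B$ never rejects a box that contains $B$. It therefore stores a box inside $B$ with value $v$. ∎

**Lemma 11.** *The maintained value is at least $\mathrm{OPT}/200$.*

*Proof.* Take the aligned tree of Lemma 6. We prove by induction that every container $Z$ satisfies
$$\Phi_{2\theta}(Z)\ge e^{-2\theta h(Z)}w(Z)-6p^2\eta\sum_{Y}\nu(Q(Y)),\tag{6}$$
where $Y$ ranges over the containers in the subtree of $Z$.

Call a container child *wide* if it has the same $x$-range as its parent, and *tall* if it has the same $y$-range. No child is both, since it would equal its parent. Distinct wide and tall children would intersect. By symmetry we may therefore assume that $Z$ has no tall child.

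Let $\mathcal Z$ consist of $Z$ and all containers reached from it by passing only to wide children. Their cells all have the same $x$-range $I$. The *host* of $Z$ is $Q(Z)$. The host of any other $Y\in\mathcal Z$ is the cell of its parent.

Remove from each $Y\in\mathcal Z$ its wide children. What remains is a collection of disjoint horizontal slabs of $Z$, and every other child of $Y$ lies in one of the slabs left in $Y$. Let $H$ be the host of $Y$. We claim the following.

- All sides of these slabs and children lie on $G^+(H)$ or on sides of $Z$.
- Each container child in these slabs avoids the center of $H$ and has at least three sides on $G^+(H)$.

For $Y=Z$ this follows from alignment. A container child with two sides on the boundary of $Z$ would share a corner with $Z$, or be wide or tall.

Now let $Y\ne Z$. Since $Y$ is wide and shares no corner with its parent, its horizontal sides lie on $G(H)$. Stretching $Y$ to the $x$-range $I$ gives a box with sides on $G(H)$ and the same cell as $Y$. Hence $G(Q(Y))\subseteq G^+(H)$. A side of a slab or child can thus be off $G^+(H)$ only if it lies on a vertical side of $Z$. For a container child that is not wide, this happens on at most one side. Also, $Y$ itself avoids the center of $H$. This proves the claim.

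So each slab is a horizontal piece of $Z$, owned by $H$, with depth $h(Z)-h(H)$. The children in it form an admissible $k$-simple family. A leaf $B$ has $\mathrm{val}_H(B)\ge w(B)$. A container $B$ has $\mathrm{val}_H(B)\ge\Phi_{2\theta}(B)-3\eta\nu(H)$ by Lemma 10, and we apply (6) to it. Since $h(B)\le h(H)$, the discount factors combine to
$$e^{-2\theta(h(Z)-h(H))}\,e^{-2\theta h(B)}\ge e^{-2\theta h(Z)}.$$
The weights of the children in all slabs sum to $w(Z)$. The cell of a member of $\mathcal Z$ is charged the error of Lemma 10 only by that member's children and grandchildren, so at most $2p^2$ times. The inductive errors involve only containers outside $\mathcal Z$, each once. This proves (6).

Apply (6) and (5) to the root. The containers have distinct cells, so Lemma 1 bounds all additive errors by $O(p^2\eta s^4)\,\mathrm{OPT}=o(\mathrm{OPT})$. The discount is $e^{-4\theta s}=e^{-1/100}$. The lemma follows because $e^{-1/100}/192>1/200$. ∎

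**Running Time.** An update, including its relabelings, rebuilds $s^{O(1)}$ lists. Each list takes $s^{O(1)}$ estimates. An estimate makes $2^{O(s^{2/3}\log s)}$ oracle calls, each costing $2^{(\log s)^{O(1)}}$. Reporting takes the same bound per output rectangle, by Lemma 8(b). At most $n(s+1)^2$ cells have positive mass, and each stores $s^{O(1)}$ numbers.

Every call to Lemma 8 uses fresh randomness on an instance fixed before the call. All other arguments are deterministic, provided these calls succeed. A union bound therefore applies even if the updates depend on earlier answers. We obtain:

**Theorem 12.** *For a dynamic set of at most $n$ arbitrary weighted axis-parallel rectangles, we can maintain a value $v$ with $\mathrm{OPT}/200\le v\le\mathrm{OPT}$ in worst-case update time $2^{O(\log^{2/3}n\,\log\log n)}$ and space $n\log^{O(1)}n$. An independent set of weight at least $v$ can be reported within the same time bound per rectangle. The guarantees hold with high probability against an adaptive adversary.*

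**Corollary 13.** *A $200$-approximate maximum weight independent set of $n$ rectangles can be computed deterministically in time $n\cdot2^{(\log\log n)^{O(1)}}$.*

*Proof.* Build every list once, by increasing cell area. Replace Lemma 8 by exact interval scheduling on the pieces whose owners have positive mass. If $Q$ has $n_Q$ subcells of positive mass, building its list takes time $n_Q2^{(\log s)^{O(1)}}$. The same bound holds for one reporting call on a box with cell $Q$, and these calls have distinct cells. Finally, $\sum_Qn_Q\le n(s+1)^4$. ∎

**Corollary 14.** *For fixed $d\ge2$, an $O(\log^{d-2}n)$-approximation for weighted axis-parallel boxes in $\mathbb R^d$ can be maintained with the bounds of Theorem 12.*

*Proof.* Group the boxes by the smallest dyadic intervals containing their last $d-2$ projections. Within a group these projections have a common point, so the problem is planar and Theorem 12 applies. Boxes from different groups with the same tuple of interval lengths are disjoint. For each of the $(s+1)^{d-2}$ tuples, maintain the sum of the values of its groups, and use the best tuple. ∎

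## 6 Conclusions

Arbitrary weighted rectangles admit a fully dynamic constant approximation with subpolynomial update time. The result is theoretical. We have not optimized the ratio, the hidden constants are very large, and we report no experiments.

Three questions remain. (i) Can the update time be made polylogarithmic? The bottleneck is Lemma 8, as everything else costs $2^{(\log\log n)^{O(1)}}$. (ii) Can the dynamic algorithm be made deterministic? (iii) What is the best ratio attainable in subpolynomial update time?

## References

1. A. Adamaszek, S. Har-Peled, A. Wiese. Approximation schemes for independent set and sparse subsets of polygons. *J. ACM* 66(4), 2019.
2. P. K. Agarwal, M. van Kreveld, S. Suri. Label placement by maximum independent set in rectangles. *Comput. Geom.* 11(3–4), 1998.
3. S. Arimoto. An algorithm for computing the capacity of arbitrary discrete memoryless channels. *IEEE Trans. Inf. Theory* 18(1), 1972.
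4. S. Bhore, T. M. Chan. Fast static and dynamic approximation algorithms for geometric optimization problems: piercing, independent set, vertex cover, and matching. *SODA* 2025. arXiv:2407.20659.
5. S. Bhore, G. Li, M. Nöllenburg. Independent sets of dynamic rectangles: algorithms and experiments. arXiv:2002.07611.
6. S. Bhore, M. Nöllenburg, C. D. Tóth, J. Wulms. Fully dynamic maximum independent sets of disks in polylogarithmic update time. *SoCG* 2024.
7. S. Cetin, Y. Chen, D. A. Goldberg. Online stochastic packing and combinatorial allocation with general correlations. arXiv:2508.13458.
8. P. Chalermsook, B. Walczak. Coloring and maximum weight independent set of rectangles. *SODA* 2021.
9. C. Fan, M. Kang. A constant approximation in deterministic $O(n\log n)$ time for maximum independent set of rectangles. arXiv:2612.44760.
10. R. Gajjala, A. Khan, R. Raman, S. Ray. A $(2+\varepsilon)$-approximation for weighted rectangle packing and a linear bound for coloring rectangles. Preprint, 2026, as cited in [9].
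11. R. Gajjala, R. Raman, S. Ray. Guillotine cuts for rectangle packings and independent sets. arXiv:2612.06102.
12. D. A. Goldberg, Y. Chen. Polynomial time algorithm for optimal stopping with fixed accuracy. arXiv:1807.02227.
13. M. Henzinger, S. Neumann, A. Wiese. Dynamic approximate maximum independent set of intervals, hypercubes and hyperrectangles. *SoCG* 2020.
14. S. Kisfaludi-Bak. A PTAS for maximum-weight independent set of rectangles. Preprint, 2026, as cited in [9].
15. R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.* 36(2), 1979.
16. J. S. B. Mitchell. Approximating maximum independent set for rectangles in the plane. *FOCS* 2021.
17. D. E. Willard. A density control algorithm for doing insertions and deletions in a sequentially ordered file in a good worst-case time. *Inf. Comput.* 97(2), 1992.
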